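\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\g}{\mathfrak g}
\newcommand{\lf}{\mathfrak l}
\newcommand{\mf}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
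\DeclareMathOperator{\rk}{rk}

\title[Quantum symmetric pairs and spherical classes]{Representations of quantum
symmetric pairs via spherical conjugacy classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a quantum symmetric pair coideal subalgebra of $U_q(\g)$, where $\g$ is any complex semisimple Lie algebra and $q$ is not a root of unity. We classify the finite dimensional simple $B$-modules, and all primitive ideals of $B$, up to sign automorphisms. Both are labeled by primitive ideals in the classical enveloping algebras of centralizers in $\g$. Each label determines a twisted conjugacy class. It belongs to a finite dimensional module if and only if this class is spherical and its weight lattice is commensurable with that of the symmetric space. The proof is uniform in the Satake diagram and is based on the 2-tensor universal K-matrix.
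\end{abstract}

\maketitle

\section{Introduction}
The finite dimensional simple modules of a quantized enveloping algebra $U_q(\g)$ have been known since the work of G.~Lusztig and M.~Rosso: up to sign automorphisms they correspond to those of $\g$. The primitive ideals were later described by A.~Joseph and G.~Letzter, see \cite{Jos95}. Here and below $\g$ is a complex semisimple Lie algebra, $G$ is the simply connected group with Lie algebra $\g$, and $q=e^{\pi i\hbar}$ with $\hbar\in\C\setminus\Q$. Thus $q$ is any nonzero complex number other than a root of unity. The case of an indeterminate $q$ is included, because the algebraic closure of $\C(q)$ is isomorphic to $\C$.

To an involution $\theta$ of $\g$ with Satake diagram $(X,\tau)$, Letzter \cite{Let99} attached a coideal subalgebra $B\subset U_q(\g)$ which quantizes $U(\g^\theta)$. The algebra $B$ has no evident triangular decomposition, and it has finite dimensional modules without a classical limit. The problem of classifying its finite dimensional simple modules goes back to \cite{Let00}, where the specializable modules are determined for semisimple $\g^\theta$. There are answers for individual families, often for restricted classes of modules. They include type AI \cite{IK05}, type AII \cite{Mol06}, type DII \cite{KSte}, the classical weight modules of \cite{Wat21}, and recent work on type AIII \cite{SW26}, \cite{Wan26}, \cite{AIII}. One-dimensional modules are studied in \cite{Sch26}. The general problem is recorded as open in \cite{SW26} and \cite{IBS}. In this paper we solve it for all Satake diagrams, up to twisting by the finite group $\Gamma$ of sign automorphisms defined in Section \ref{sec:qsp}.

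Let $P$ be the weight lattice, let $\Theta=-w_X\tau$ be the involution of $P$ induced by $\theta$, and set $P^{\pm\Theta}=\ker(1\mp\Theta)$. Let $\sigma=-w_0\tau$, an automorphism of the Dynkin diagram, and consider the coset $G\sigma\subset G\rtimes\langle\sigma\rangle$. To fix logarithms, choose a $\Q$-subspace $\LL\subset\C$ with
\[
  \Q\subseteq\LL,\qquad \C=\LL\oplus\hbar^{-1}\Q .
\]
Every nonzero complex number is then uniquely a product of a root of unity and a power $q^{2l}$ with $l\in\LL$. We call an infinitesimal character \emph{admissible} if it is an $\LL$-linear combination of integral weights. A \emph{label} is a $G$-conjugacy class of pairs $(s,\p)$, where $s\in G\sigma$ has finite order and $\p$ is a primitive ideal of $U(\g^s)$ with admissible infinitesimal character.

The associated variety of $\p$ is the closure of the $G^s$-orbit of a nilpotent element $x\in\g^s$, see \cite{Jos85}. Let $m(\p)$ be the multiplicity of $\gr (U(\g^s)/\p)$ along this orbit, and let
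\[
  \cO=\cO(s,\p)\subset G\sigma
\]
be the $G$-conjugacy class of $s\exp(x)$. Write $P(\cO)\subseteq P$ for the lattice of weights of the Borel semi-invariant rational functions on $\cO$. The class $\cO$ is \emph{spherical} if a Borel subgroup has a dense orbit on it.

\medskip
\noindent{\bf Theorem I} (Theorem \ref{thm:fd}) \textit{The $\Gamma$-orbits of finite dimensional simple $B$-modules are in bijection with the labels $(s,\p)$ for which $\cO$ is spherical and $P(\cO)$ is a subgroup of finite index in $P^{-\Theta}$. If $M$ has the label $(s,\p)$ then
\begin{equation}\label{eq:dim}
  |\Gamma\cdot M|\,(\dim M)^2=2^{\rk P^\Theta}\,[P(\cO):(1-\Theta)P]\;m(\p).
\end{equation}}
\medskip

The index in \eqref{eq:dim} means the quotient of the indices of the two lattices in $P^{-\Theta}$. The data in Theorem I are classical and known. For spherical conjugacy classes see \cite{CCC05} and \cite{Lu11}, and for the primitive ideals with a given associated variety see \cite{BV82}, \cite{BV83}. The symmetric space $G/G^\theta$ occurs as one of the classes and contributes the simple $\g^\theta$-modules. The remaining classes produce further series, such as the nonclassical series of \cite{IK05}. In Section \ref{sec:examples} we list the series for the split pairs of types $G_2$, $F_4$ and $E_8$. Formula \eqref{eq:dim} determines the size of the orbit and the dimension only in combination, and we do not study extensions between simple modules.

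Theorem I is deduced from a description of the whole primitive spectrum. Let $X(\cO)$ be the set of nodes $j$ for which the simple root $\alpha_j$ is orthogonal to $P(\cO)$.

\medskip
\noindent{\bf Theorem II} (Theorem \ref{thm:prim}) \textit{The $\Gamma$-orbits of primitive ideals of $B$ are in bijection with the labels $(s,\p)$ for which $X(\cO)\subseteq X$. Inclusions between primitive ideals correspond to inclusions $\p\subseteq\p'$ for a common element $s$.}
\medskip

Our starting point is the theorem of S.~Kolb \cite{Kol20} that $B$-modules form a braided module category, with braiding given by a 2-tensor universal K-matrix. Kolb pairs this K-matrix with quantum traces and obtains the center of $B$. We pair it with all matrix coefficients, which gives a map $\phi$ from the $\sigma$-twisted reflection equation algebra $A$ to $B$. We show that $B$ can be recovered from the invariants in $A$ of a parabolic nilradical. As a result the prime ideals of $B$ correspond to those equivariant prime ideals $J\subset A$ which satisfy a condition on the highest weights of $A/J$. Finite codimension can be read off from the multiplicities in $A/J$ as well. The ideals $J$ and these multiplicities depend only on the braided category of $U_q(\g)$-modules. They can therefore be computed with the Knizhnik--Zamolodchikov (KZ) associator, where they become classical.

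Several ideas come from earlier work. Reflection equation algebras are related to coideal subalgebras in \cite{KS09} and \cite{DM20}, and to braided module categories in \cite{BBJ18}. Our maps between ideals are modeled on those of I.~Losev for finite W-algebras \cite{Los11}. Section \ref{sec:regular} is a quantum counterpart of the link between conjugacy classes and Bruhat cells in \cite{CCC05} and \cite{Lu11}. Twisted conjugacy classes also govern the representations of $B$ at roots of unity \cite{SZ26}. The cyclotomic KZ associators are due to B.~Enriquez and P.~Etingof \cite{EE05}, \cite{Enr07}. For elements of order two they were compared with quantum symmetric pairs in \cite{DNTY19} and \cite{DNTY23}. We need elements of every finite order, but we do not need that comparison.

Section \ref{sec:REA} introduces $A$ and $\phi$. Section \ref{sec:ideals} describes the prime ideals of $B$ in terms of $A$. Section \ref{sec:KZ} determines the relevant ideals of $A$, and Section \ref{sec:class} combines the two results.

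\section{The twisted reflection equation algebra}\label{sec:REA}
In this section we fix notation, recall the main theorem of \cite{Kol20}, and derive the first properties of the map $\phi$. We also show that $A$ is free over its invariants.

\subsection{Quantum group notation}
We use the conventions of \cite{Kol20}. Let $I$ be the set of nodes, $\varpi_i$ the fundamental weights, $Q$ the root lattice and $T\subset G$ the maximal torus. For $\lambda\in P$ set $\lambda_i=(\lambda,\alpha_i^\vee)$. We write $U$ for the simply connected form of $U_q(\g)$. It has generators $E_i$, $F_i$ and grouplike elements $K_\mu$ for $\mu\in P$, with $K_i=K_{\alpha_i}$ and
\[
 \Delta(E_i)=E_i\ot1+K_i\ot E_i,\qquad \Delta(F_i)=F_i\ot K_i^{-1}+1\ot F_i .
\]
The symbol $\doteq$ denotes equality up to a nonzero scalar.

Let $\cV$ be the category of finite dimensional $U$-modules of type 1, with simple objects $V(\nu)$ for $\nu\in P^+$. For $\gamma\in P$ let $v_\gamma$ be an extremal vector of weight $\gamma$ in the simple module which has $\gamma$ as an extremal weight. On vectors of weights $\gamma$ and $\gamma'$ the braiding of $\cV$ is
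\begin{equation}\label{eq:c}
  c_{V,V'}(v\ot v')=q^{-(\gamma,\gamma')}\sum_{\beta\in Q^+}F^\beta v'\ot E_\beta v .
\end{equation}
Here $F^\beta\ot E_\beta\in U^-_{-\beta}\ot U^+_\beta$ is shorthand for a component of the quasi R-matrix. It equals $1\ot1$ for $\beta=0$, and it is a nonzero multiple of $F_i\ot E_i$ for $\beta=\alpha_i$. The ribbon element $\mathsf v$ acts on $V(\nu)$ by $q^{(\nu,\nu+2\rho)}$. We need four standard facts, all valid when $q$ is not a root of unity.
\begin{enumerate}
\item[(F1)] The Cartan product $V(\nu)\ot V(\nu')\to V(\nu+\nu')$, $v\ot v'\mapsto vv'$, has no zero divisors \cite[9.1]{Jos95}.
\item[(F2)] Let $Y\in\cV$. Taking the coefficient of $v_\nu$ identifies the highest weight vectors of weight $\nu+\gamma$ in $V(\nu)\ot Y$ with $\{y\in Y_\gamma\mid E_i^{\nu_i+1}y=0\ \forall i\}$. Taking the coefficient of $v_{w_0\nu}\ot v_\mu$ identifies $\Hom_U(Y,V(\nu)\ot V(\mu))$ with $\{\ell\in (Y_{w_0\nu+\mu})^*\mid \ell\circ E_i^{\mu_i+1}=0\ \forall i\}$. See \cite[23.3, 31.2]{Lus94}.
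\item[(F3)] The space $Y^*$ has a weight basis, the dual canonical basis, such that each subspace $\{\ell\mid\ell\circ E_i^k=0\}$ is spanned by a part of it \cite{Kas93}.
\item[(F4)] Pairing the second leg of the double braiding with matrix coefficients is an injective map $\bigoplus_\nu V(\nu)\ot V(\nu)^*\to U$, see \cite[7.1]{Jos95} and \cite[Proposition 4.1]{Kol20}.
\end{enumerate}

\subsection{Twisted braidings}\label{sec:twisted}
For $V\in\cV$ let $V^\sigma$ be the twist of $V$ by $\sigma$. Let $V^\vee$ be the dual of $V^\sigma$, with evaluation $\ev:V^\sigma\ot V^\vee\to\C$. Then $V(\nu)^\vee\cong V(\tau\nu)$. A \emph{$\sigma$-braiding} on a right module category over $\cV$ is a natural isomorphism $e_{M,V}:M\ot V\to M\ot V^\sigma$ such that
\begin{align}
 e_{M\ot Y,V}&=c_{V^\sigma,Y}\;e_{M,V}\;c_{Y,V},\label{eq:E1}\\
 e_{M,V\ot V'}&=c^{-1}_{V^\sigma,V'^\sigma}\;e_{M,V'}\;c_{V^\sigma,V'}\;e_{M,V}.\label{eq:E2}
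\end{align}
Identity morphisms and associators are suppressed. These are the twisted axioms of a braided module category in the normalization of \cite[Remark 2.4]{Kol20}.

The \emph{twisted reflection equation algebra} $A$ is the quotient of $\bigoplus_{V\in\cV}V\ot V^\vee$ by the relations $\varphi(v)\ot f=v\ot (f\circ\varphi)$ for all morphisms $\varphi$ in $\cV$. Its product is
\begin{equation}\label{eq:prod}
 (v\ot f)\cdot a=v\ot c_{V^\vee,V'\ot V'^\vee}(f\ot a)\in(V\ot V')\ot(V'^\vee\ot V^\vee)
\end{equation}
for $a\in V'\ot V'^\vee$. This makes $A$ a $U$-module algebra with Peter--Weyl decomposition
\[
  A=\bigoplus_{\nu\in P^+}A_\nu,\qquad A_\nu=V(\nu)\ot V(\tau\nu).
\]
Each $A_\nu$ generates the unit ideal, because $V(\nu)\ot V(\nu)^*$ contains the trivial module. For $v\in V(\nu)$ we write $[v]=v\ot v_{\tau\nu}\in A_\nu$. These elements generate $A_\nu$ as a $U$-module. We have $E_i[v]=[E_iv]$, and \eqref{eq:c} and \eqref{eq:prod} give $[v][v']\doteq[vv']$ for weight vectors $v,v'$.

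For $Y\in\cV$ define an isomorphism $\omega_Y:Y\ot A\to A\ot Y$ on $Y\ot V\ot V^\vee$ by $\omega_Y=c^{-1}_{V^\vee,Y}\,c_{Y,V}$. The next lemma is the twisted form of a construction in \cite{BBJ18}.

\begin{lem}\label{lem:action}
Let $e$ be a $\sigma$-braiding. The morphisms $\ev\circ e_{M,V}:M\ot V\ot V^\vee\to M$ define a right action $\rho_M:M\ot A\to M$. It is natural in $M$ and satisfies $\rho_{M\ot Y}=\rho_M\,\omega_Y$.
\end{lem}
\begin{proof}
Naturality of the braiding gives $\ev\circ c_{V^\sigma,Y}=\ev\circ c^{-1}_{V^\vee,Y}$ and $\ev\circ c^{-1}_{Y,V^\sigma}=\ev\circ c_{Y,V^\vee}$ on $V^\sigma\ot Y\ot V^\vee$. The first identity and \eqref{eq:E1} give the formula for $\rho_{M\ot Y}$. Now let $Y=V'\ot V'^\vee$. By \eqref{eq:E2} and the second identity for $V'$, a product \eqref{eq:prod} acts through $\ev\circ\rho_M\circ c_{V^\sigma,Y}\circ c_{V^\vee,Y}\circ e_{M,V}$. By the first identity this equals $\rho_M\circ\ev\circ e_{M,V}$, which proves associativity.
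\end{proof}

Let $\cF(A)$ be the module category of free $A$-modules. It has the same objects as $\cV$, and the morphisms from $Y$ to $Y'$ are the $U$-linear maps $Y\to A\ot Y'$. By Lemma \ref{lem:action} each object $M$ of a $\sigma$-braided module category defines a module functor
\[
  \Phi_M:Y\mapsto M\ot Y,\qquad \varphi\mapsto\rho_M\circ\varphi
\]
on $\cF(A)$. Coevaluation gives a map $\mathbf e_V:V\to(V\ot V^\vee)\ot V^\sigma$. This is a morphism from $V$ to $V^\sigma$ in $\cF(A)$, and $\Phi_M(\mathbf e_V)=e_{M,V}$.

\subsection{Quantum symmetric pairs}\label{sec:qsp}
Let $\cM_X\subset U$ be the Hopf subalgebra generated by $E_j,F_j,K_j^{\pm1}$ for $j\in X$, and let $Q_X$ be its root lattice. The algebra $B=B_{\mathbf c,\mathbf s}$ is generated by $\cM_X$, the elements $K_\eta$ for $\eta\in P^\Theta$, and
\[
  B_i=F_i+c_i\theta_q(F_iK_i)K_i^{-1}+s_iK_i^{-1}\qquad\text{for }i\notin X,
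\]
where $\theta_q(F_iK_i)\in U^+_{-\Theta\alpha_i}$, see \cite[Definition 3.6]{Kol20}. The defining relations show that, as an algebra, $B_{\mathbf c,\mathbf s}$ does not depend on the choice of parameters \cite[Theorem 7.1]{Kol14}, \cite[Section 2]{Wat21}. We therefore take $\mathbf s=0$, and for the $c_i$ we take powers of $q^{1/2}$ which satisfy the conditions of \cite[Section 3.3]{Kol20}. The coproduct of $B_i$ satisfies
\begin{equation}\label{eq:DeltaB}
 \Delta(B_i)\in B_i\ot K_i^{-1}+1\ot F_i+B\ot\sum_{\beta\ge\alpha_{\tau(i)}}U^+_\beta K_i^{-1}.
\end{equation}

Let $\Gamma$ be the group of pairs $(t,\chi)$ of homomorphisms $P\to\{\pm1\}$ for which the product $t\chi$ is $\Theta$-invariant. It acts on $U$ by the \emph{sign automorphisms}
\[
  E_i\mapsto t(\alpha_i)\chi(\alpha_i)E_i,\qquad F_i\mapsto t(\alpha_i)F_i,\qquad K_\mu\mapsto\chi(\mu)K_\mu .
\]
These send $B_i$ to $t(\alpha_i)B_i$ and hence preserve $B$. Viewing $t$ as an element of $T$, we have $\Delta\circ g=(g\ot\Ad t)\circ\Delta$ for $g=(t,\chi)$.

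\begin{thm}[{\cite[Propositions 3.10, 3.15 and Theorem 3.16]{Kol20}}]\label{thm:Kolb}
The category of $B$-modules has a $\sigma$-braiding. The map $e_{M,V}$ is the action on $M\ot V^\sigma$ of
\begin{equation}\label{eq:K}
  R^\theta\cdot R_X^{TT}\cdot\kappa^-\kappa^{-\Theta}\cdot(1\ot\mathsf v\,\xi\, T_{w_X}^{-1}T_{w_0}^{-1}).
\end{equation}
Here $R^\theta\in\prod_{\beta\in Q^+}B\ot U^+_\beta$, and $R_X^{TT}$ is a series in $\cM_X\ot\cM_X$ whose second leg lowers weights. Both have constant term $1\ot1$. The factor $\kappa^-\kappa^{-\Theta}$ acts as $K_{-\gamma-\Theta\gamma}\ot1$ if the second leg has weight $\gamma$. The element $\xi$ acts on weight spaces by nonzero scalars, and the $T_w$ are Lusztig's braid group operators.
\end{thm}

\begin{rema}
In \cite{Kol20} the parameter $q$ is an indeterminate. The coefficients of $R^\theta$ are obtained there from a recursion for $(1\ot r_i)(R^\theta)$, where the $r_i$ are Lusztig's skew derivations. The coefficients of this recursion are regular away from $0$ and the roots of unity, and $\bigoplus_ir_i$ remains injective on $U^+_\beta$ for $\beta\neq0$ at each such value of $q$. Hence $R^\theta$ specializes, with first leg in $B$, and so does the theorem. After the $U$-legs have been evaluated, all its assertions are identities between matrices over $B$. They therefore hold for $B$-modules of any dimension.
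\end{rema}

By Lemma \ref{lem:action} there is an algebra antihomomorphism
\[
  \phi:A\to B\qquad\text{with}\qquad\rho_M(m\ot a)=\phi(a)m .
\]
The fact that $\rho_M$ is $B$-linear means that
\begin{equation}\label{eq:equiv}
  b\,\phi(a)=\phi(b_{(2)}a)\,b_{(1)}\qquad\text{for all }b\in B,\ a\in A.
\end{equation}

\begin{lem}\label{lem:faithful}
The kernel of $\phi$ contains no nonzero $U$-submodule.
\end{lem}
\begin{proof}
Let $M\in\cV$. Let $A'=\bigoplus_\nu V(\nu)\ot V(\nu)^*$ be the untwisted algebra, and let $\rho'_M$ be its action defined by the double braiding. Relation \eqref{eq:E1} for the trivial module gives
\[
 \rho_M\circ c_{M,A}^{-1}=\rho'_M\circ c_{M,A'}^{-1}\circ(k\ot\id_M),
\]
where $k:A\to A'$ is the linear bijection $v\ot f\mapsto e_{\C,V}(v)\ot f$. Let $Y'$ be the set of $y\in A'$ such that $\rho'_Mc^{-1}_{M,A'}$ vanishes on $y\ot M$ for all $M\in\cV$. This is a $U$-submodule, because $\rho'_M$ is $U$-linear. Hence $\rho'_M$ vanishes on $M\ot Y'$, and $Y'=0$ by (F4). If $Y\subseteq\ker\phi$ is a $U$-submodule then $k(Y)\subseteq Y'$, so $Y=0$.
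\end{proof}

\begin{lem}\label{lem:comm}
Every $U$-submodule $Y\subseteq A$ satisfies $AY=YA$, and the subalgebra $Z=A^U$ of invariants is central. For $x\in A$ of weight $\lambda$ and $v\in V(\nu)$ of weight $\gamma$ one has
\begin{equation}\label{eq:comm}
  x\,[v]=\sum_{\beta\in Q^+}q^{(\lambda,\tau\nu-\gamma)+(\beta,\tau\nu)}\,[F^\beta v]\,(E_\beta x).
\end{equation}
\end{lem}
\begin{proof}
We may assume that $Y$ is finite dimensional. Naturality of $\rho$ with respect to the morphism $\rho_M:M\ot Y\to M$ gives $\rho_M\rho_M=\rho_M\rho_{M\ot Y}=\rho_M\rho_M\omega_Y$ on $M\ot Y\ot A$. So if $\mathrm{mult}$ denotes the product of $A$, the image of the $U$-linear map $\mathrm{mult}-\mathrm{mult}\circ\omega_Y$ lies in $\ker\phi$. By Lemma \ref{lem:faithful} we have $\mathrm{mult}=\mathrm{mult}\circ\omega_Y$. All claims follow from this and \eqref{eq:c}.
\end{proof}

For $V=V(\nu)$ let the \emph{layer} $V^k$ be the sum of the weight spaces $V_{\nu-\beta}$ for which $\beta$ contains exactly $k$ simple roots outside $X$, counted with multiplicity. The top layer $V^0$ is a simple $\cM_X$-module. For $\mu\in P^+$ define
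\[
  d_\mu=[v_{-\Theta\mu}]=v_{w_X\tau\mu}\ot v_\mu\in A_{\tau\mu}.
\]
This element has weight $\mu-\Theta\mu$, it generates $V(\tau\mu)^0\ot V(\mu)^0$ as an $\cM_X$-module, and $d_\mu d_{\mu'}\doteq d_{\mu+\mu'}$.

\begin{lem}\label{lem:corner}
One has $\phi(d_\mu)\doteq K_{\mu+\Theta\mu}$, and $\phi$ vanishes on $V(\tau\mu)^k\ot V(\mu)^0$ for $k>0$.
\end{lem}
\begin{proof}
Let $V=V(\tau\mu)$. The module $V^\sigma$ has lowest weight $-\mu$, and the functionals in $V(\mu)^0$ are supported on the weights in $-\mu+Q_X$. A vector of weight $\gamma=\tau\mu-\beta$ in $V$ has weight $\sigma\gamma$ in $V^\sigma$. The last factor of \eqref{eq:K} takes it to the weight $w_Xw_0\sigma\gamma=\Theta\gamma\in-\mu+\tau\beta+Q_X$. The other factors add elements of $Q^++Q_X$. This proves the second claim. For $\gamma=-\Theta\mu$ the last factor produces a lowest weight vector. Then only the constant terms of $R_X^{TT}$ and $R^\theta$ contribute, and $\kappa^-\kappa^{-\Theta}$ gives $K_{\mu+\Theta\mu}$.
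\end{proof}

\subsection{Freeness over the invariants}
The algebra $Z=A^U$ has a basis of elements $z_\nu\in A_\nu$, indexed by the $\nu\in P^+$ with $\sigma\nu=\nu$. We filter $A$ by giving $A_\nu$ the degree $(\nu,2\rho)$. The following argument adapts \cite{Bau00} to the twisted case.

\begin{prop}\label{prop:free}
For $Y\in\cV$ the $Z$-module $\Hom_U(Y,A)$ is free of rank $\sum_{\gamma\in(1-\sigma)P}\dim Y_\gamma$. If an endomorphism of this module raises degrees by at most $k$, then its trace has degree at most $k$.
\end{prop}
\begin{proof}
By (F2) the space $\Hom_U(Y,A_{\tau\mu})$ is identified with the space of $\ell\in(Y_{\mu-\sigma\mu})^*$ such that $\ell\circ E_i^{\mu_i+1}=0$ for all $i$. Normalize $z_\nu$ so that it corresponds to $\ell=1$. Since $(v\ot f)z_\nu=v\ot z_\nu\ot f$, multiplication by $z_\nu$ in $\gr A$ preserves $\ell$ and replaces $\mu$ by $\mu+\tau\nu$.

Choose a basis as in (F3). For a basis vector $\ell\in(Y_\gamma)^*$ let $\varepsilon_i\geq0$ be minimal with $\ell\circ E_i^{\varepsilon_i+1}=0$. Then $\ell$ occurs exactly for the weights $\mu$ with $\mu-\sigma\mu=\gamma$ and $\mu_i\ge\varepsilon_i$ for all $i$. If $\gamma\in(1-\sigma)P$, these weights form a translate of $(P^+)^\sigma$, and otherwise there are none. Hence $\gr\Hom_U(Y,A)$ is free over $\gr Z$ of the stated rank. A homogeneous basis lifts to a $Z$-basis $(\varphi_l)$ with $\deg\sum_l z^{(l)}\varphi_l=\max_l(\deg z^{(l)}+\deg\varphi_l)$. In this basis the diagonal entries of the endomorphism have degree at most $k$.
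\end{proof}

\section{Prime ideals of $B$}\label{sec:ideals}
We now compare ideals of $B$ with $U$-stable ideals of $A$. In Section \ref{sec:grading} we recover $B$ from a subalgebra of $A$ by inverting the elements $d_\mu$. In Section \ref{sec:regular} we determine which ideals survive this localization. The result is Theorem \ref{thm:spec}.

\subsection{A grading of $B$}\label{sec:grading}
For an ideal $\cI\subseteq B$ set
\[
  \cI^\dagger=\{a\in A\mid\phi(Ua)\subseteq\cI\}.
\]
This is a $U$-stable ideal of $A$. For a direct sum $Y$ of objects of $\cV$ let $Y^\n$ be the $\cM_X$-submodule generated by the highest weight vectors. Equivalently, $Y^\n$ is the joint kernel of all $U^+_\beta$ with $\beta\notin Q_X$. The functor $Y\mapsto Y^\n$ is exact, and $A^\n$ is a subalgebra of $A$. We denote its weight spaces by $A^\n_\gamma$.

\begin{lem}\label{lem:generate}
Let $\cI\subseteq B$ be an ideal and let $\delta:A\to B$ be a linear map which satisfies \eqref{eq:equiv} in place of $\phi$.
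\begin{enumerate}
\item The subspace $\delta^{-1}(\cI)$ is stable under $\cM_X$. If it contains a $U^+$-stable sum $Y$ of weight subspaces, then it contains $UY$.
\item An element $a\in A^\n_\gamma$ lies in $\cI^\dagger$ if and only if $\phi(a)\in\cI$. In particular $\phi$ is injective on $A^\n_\gamma$.
\end{enumerate}
\end{lem}
\begin{proof}
For $u\in\cM_X$ relation \eqref{eq:equiv} gives $\delta(ua)=u_{(2)}\delta(a)S^{-1}(u_{(1)})$. For $i\notin X$ relations \eqref{eq:equiv} and \eqref{eq:DeltaB} give
\begin{equation}\label{eq:Fi}
 \delta(F_ia)\in B_i\delta(a)-\delta(K_i^{-1}a)B_i+\sum_{\beta\ge\alpha_{\tau(i)}}\delta(U_\beta^+K_i^{-1}a)B .
\end{equation}
Hence $Y+\sum_{i\in I}F_iY$ again satisfies the hypothesis on $Y$, and (1) follows by induction. For (2) apply (1) to $Y=\cM_Xa$. The last claim is the case $\cI=0$, by Lemma \ref{lem:faithful}.
\end{proof}

Define an abelian group by
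\[
  \Xi=(P\times P^\Theta)\big/\{(\mu-\Theta\mu,\,-\mu-\Theta\mu)\mid\mu\in P\}.
\]
For $\zeta\in\Xi$ let $B_\zeta$ be the union of the spaces $\phi(A^\n_\gamma)K_\eta$ over all representatives $(\gamma,\eta)$ of $\zeta$. This union is directed, because Lemma \ref{lem:corner} gives
\begin{equation}\label{eq:shift}
  \phi(a)K_\eta\doteq\phi(ad_\mu)K_{\eta-\mu-\Theta\mu}\qquad\text{for }a\in A^\n_\gamma,\ \mu\in P^+ .
\end{equation}
Here we use the relation $K_\eta\phi(a)K_\eta^{-1}=q^{(\eta,\gamma)}\phi(a)$, which is a case of \eqref{eq:equiv}.

\begin{prop}\label{prop:grading}
The spaces $B_\zeta$ form an algebra grading $B=\bigoplus_{\zeta\in\Xi}B_\zeta$. An ideal of $B$ is graded if and only if it is $\Gamma$-stable.
\end{prop}
\begin{proof}
Clearly $B_\zeta B_{\zeta'}\subseteq B_{\zeta+\zeta'}$. To see that the $B_\zeta$ span $B$, it suffices to show that each generator of $B$ lies in one of them. This is clear for the $K_\eta$. Fix a regular dominant weight $\mu$ and put $\eta=\mu+\Theta\mu$. For $j\in X$ relation \eqref{eq:equiv} and Lemma \ref{lem:corner} give
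\[
 \phi(F_jd_\mu)\doteq(1-q^{-2(\mu,\alpha_j)})F_jK_\eta,\qquad
 \phi(E_jd_\mu)K_j\doteq(1-q^{2(\mu,\alpha_j)})E_jK_\eta .
\]
As $E_jd_\mu,F_jd_\mu\in A^\n$, this settles the generators of $\cM_X$.

Let $i\notin X$. For $a=d_\mu$ the sum in \eqref{eq:Fi} vanishes, so $\phi(F_id_\mu)\doteq(1-q^{-2(\mu,\alpha_i)})B_iK_\eta$. Write $\nu=\tau\mu$, $V=V(\nu)$ and $W=V(\mu)$. Then $F_id_\mu$ lies in $Y=(V^0\ot W^1)\oplus(V^1\ot W^0)$, and $\phi$ vanishes on the second summand. It is therefore enough to show that $Y\cap A^\n$ projects onto $V^0\ot W^1$. The projection is $\cM_X$-linear, so we only need to lift $\cM_X$-highest weight vectors. Such a vector is determined by its coefficient $w\in W^1$ of $v_\nu$, and $E_j^{\nu_j+1}w=0$ for $j\in X$. For $k\notin X$ we have $E_k^2w=0$ and $\nu_k\ge1$. Hence (F2) provides a lift which is a highest weight vector for $U$.

Next let $g=(t,\chi)\in\Gamma$. The map $\delta=\phi-g\circ\phi\circ t^{-1}$ satisfies \eqref{eq:equiv}, since $\Delta\circ g=(g\ot\Ad t)\circ\Delta$. For every $\mu\in P^+$ we have $t(\mu-\Theta\mu)=\chi(\mu+\Theta\mu)$, so Lemma \ref{lem:corner} shows that $\delta$ vanishes on $d_\mu$ and on $[V(\tau\mu)^k]$ for $k>0$. By Lemma \ref{lem:generate}(1) it vanishes on $[V(\tau\mu)]$ and then on $A_{\tau\mu}$. Thus $g$ acts on $B_{(\gamma,\eta)}$ by $t(\gamma)\chi(\eta)$. Conjugation by $K_{\eta'}$ acts on the same space by $q^{(\eta',\gamma)}$.

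These characters separate the points of $\Xi$. Indeed, those of the second kind have as joint kernel the classes with $\gamma\in P^{-\Theta}$. Taking $\mu=\gamma-\eta$ shows that these classes have order at most two, so they form the torsion subgroup of $\Xi$. Its points are separated by $\Hom(\Xi,\pm1)$, and every such character comes from $\Gamma$ because $P^\Theta$ is a direct summand of $P$. Hence the sum of the $B_\zeta$ is direct. The last claim follows since every ideal is stable under conjugation by the $K_{\eta'}$.
\end{proof}

\subsection{Regular elements}\label{sec:regular}
A proper $U$-stable ideal $J\subset A$ is called \emph{$U$-prime} if $J_1J_2\subseteq J$ implies $J_1\subseteq J$ or $J_2\subseteq J$ for all $U$-stable ideals $J_1,J_2$. Throughout this subsection $J$ is $U$-prime and we calculate in $\bar A=A/J$. Define
\[
  X(J)=\{j\in I\mid \lambda_j\text{ is bounded as $\lambda$ runs over the highest weights of }\bar A\}.
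\]

\begin{lem}\label{lem:regular}
Let $\gamma\in P$ and $d=[v_\gamma]$. If $d$ is not nilpotent in $\bar A$, then $xd\neq0$ for all nonzero $x\in\bar A$.
\end{lem}
\begin{proof}
Write $d^n\doteq v_{n\gamma}\ot f_n$, where $f_n$ is a highest weight vector. Fix $k\geq1$. We claim that $E_id^n$ and $F_id^n$ lie in $d^kA$ for large $n$. By (F1), multiplication by $v_{k\gamma}$ embeds the weight space $(n-k)\gamma\pm\alpha_i$ of $Uv_{(n-k)\gamma}$ into the weight space $n\gamma\pm\alpha_i$ of $Uv_{n\gamma}$. The dimensions of these spaces are bounded by a value of Kostant's partition function, so the embedding is onto for large $n$. Hence $[E_iv_{n\gamma}]$ and $[F_iv_{n\gamma}]$ lie in $d^kA$. Moreover $v_{k\gamma}\ot v_{(n-k)\gamma}$ lies in the Cartan component, so \eqref{eq:prod} and (F1) give
\[
 v_{n\gamma}\ot F_if_n\doteq d^k\cdot(v_{(n-k)\gamma}\ot F_if_{n-k}).
\]
This proves the claim.

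Let $x$ be a weight vector with $xd^k=0$. Applying $E_i$ and $F_i$ to $xd^n=0$ and using the claim, we get $(E_ix)d^n=(F_ix)d^n=0$ for large $n$. By iteration the finite dimensional module $Y=Ux$ satisfies $Yd^n=0$ for some $n$. The right annihilator of $Y$ is $U$-stable, so $YY'=0$ for $Y'=Ud^n\neq0$. By Lemma \ref{lem:comm} the spaces $\bar AY$ and $Y'\bar A$ are $U$-stable ideals. Their product is zero, and hence $x=0$.
\end{proof}

\begin{lem}\label{lem:nilpotent}
If $[v_{\varpi_k}]$ is nilpotent in $\bar A$, then $\tau(k)\in X(J)$.
\end{lem}
\begin{proof}
Let $v$ run through a weight basis of $V(\varpi_k)$ in order of decreasing height, and let $y_1,y_2,\dots$ be the corresponding elements $[v]\in\bar A$. Let $R$ be the subalgebra which they generate, and let $\mathfrak N_l$ be the ideal of $R$ generated by $y_1,\dots,y_{l-1}$. By \eqref{eq:comm} we have $y_ly_{l'}\doteq y_{l'}y_l$ modulo $\mathfrak N_l$ for all $l'$. So if $\mathfrak N_l$ and $y_l$ are nilpotent, then $\mathfrak N_{l+1}$ is nilpotent. The products of $n$ generators span the image of $[V(n\varpi_k)]$. This image is nonzero, because $A_{n\varpi_k}$ generates the unit ideal. Hence there is a first generator $d=y_l$ which is not nilpotent, and $\mathfrak N=\mathfrak N_l$ satisfies $\mathfrak N^r=0$ for some $r$.

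Write $d=[v]$ with $v$ of weight $\gamma$. Relation \eqref{eq:comm} for $x=d$ gives
\[
  \big(1-q^{(\varpi_k,\varpi_k)-(\gamma,\gamma)}\big)d^2\in\mathfrak N,
\]
so $\gamma$ is an extremal weight. By assumption $l>1$, so $\gamma_j<0$ for some $j$. Then $F_jv=0$, and both $z=[E_jv]$ and $[v_{s_j\gamma}]$ lie in $\mathfrak N$, where $s_j$ is the simple reflection.

We show that $j=\tau(k)$. The nonzero vector $d^r$ has weight $r(\gamma+\varpi_{\tau(k)})$. If $j\ne\tau(k)$, this weight takes the value $r\gamma_j<0$ on $\alpha_j^\vee$. Then $E_j^{-r\gamma_j}d^r\neq0$, since $\bar A$ is a locally finite $U$-module. But $E_j^{-r\gamma_j}d^r\doteq[v_{s_j\gamma}]^r=0$.

It remains to show that $j\in X(J)$. Let $a\in\bar A$ be a highest weight vector of weight $\lambda$, and put $x_p=E_j^pF_j^{\lambda_j}a$. These vectors are killed by $U^+_\beta$ unless $\beta$ is a multiple of $\alpha_j$. Hence \eqref{eq:comm}, applied to $v$ and to $E_jv$, gives
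\[
  x_pd\doteq dx_p,\qquad dx_{p+1}\in\C\,x_pz+\C\,zx_p .
\]
Set $S_p=\sum_{p'+p''=p}\mathfrak N^{p'}x_0\,\mathfrak N^{p''}$, where $\mathfrak N^0=R$. If $x_pd^n\in S_p$, then
\[
  x_{p+1}d^{2n+1}\doteq d^n(dx_{p+1})d^n\in\C\,(d^nx_p)zd^n+\C\,d^nz(x_pd^n)\subseteq S_{p+1}.
\]
By induction $x_{2r}d^n\in S_{2r}=0$ for some $n$, and Lemma \ref{lem:regular} gives $x_{2r}=0$. Thus $\lambda_j<2r$.
\end{proof}

\begin{prop}\label{prop:criterion}
The ideal $J$ contains none of the elements $d_\mu$ if and only if $X(J)\subseteq X$.
\end{prop}
\begin{proof}
If $d_\mu\notin J$ then $\bar A$ has a highest weight $\lambda\in\mu+\tau\mu-Q_X^+$, and $\lambda_i\ge\mu_i$ for $i\notin X$. This proves one implication.

Assume that $X(J)\subseteq X$. As $\tau(X)=X$, Lemmas \ref{lem:regular} and \ref{lem:nilpotent} show that products of the elements $[v_{\varpi_k}]$ with $k\notin X$ are nonzero in $\bar A$. So $[v_{\nu''}]\notin J$ for every dominant weight $\nu''$ orthogonal to $Q_X$. Suppose that $d_\mu\in J$, and let $\nu=\tau\mu$ and $V=V(\nu)$. Then $J$ contains $V^0\ot(V^\vee)^0$. Choose $\nu'\in P^+$ such that $\nu''=\nu'+w_X\nu$ is dominant and orthogonal to $Q_X$, and let $V'=V(\nu')$. The braiding preserves tensor products of top layers. By \eqref{eq:prod} the ideal $J$ therefore contains the image of
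\[
  (V^0\ot V'^0)\ot\big((V'^\vee)^0\ot(V^\vee)^0\big).
\]
The $\cM_X$-modules $V^0$ and $V'^0$ are dual to each other, so $V^0\ot V'^0$ contains the highest weight vector of a submodule $V(\nu'')\subseteq V\ot V'$. The dual surjection $V'^\vee\ot V^\vee\to V(\tau\nu'')$ maps some element of $(V'^\vee)^0\ot(V^\vee)^0$ to $v_{\tau\nu''}$, because $\tau\nu''\in\tau\nu+\tau\nu'-Q_X^+$. Hence $[v_{\nu''}]\in J$, a contradiction.
\end{proof}

\subsection{The correspondence}
\begin{thm}\label{thm:spec}
The map $\cI\mapsto\cI^\dagger$ induces a bijection between the $\Gamma$-orbits of prime ideals of $B$ and the $U$-prime ideals $J\subset A$ with $X(J)\subseteq X$. For prime ideals one has $\cI^\dagger\subseteq\cI'^\dagger$ if and only if $g\cI\subseteq\cI'$ for some $g\in\Gamma$. If $J=\cI^\dagger$ then
\begin{equation}\label{eq:limit}
  \Big(B\big/\bigcap_{g\in\Gamma}g\cI\Big)_{(\gamma,\eta)}\cong\varinjlim_{\mu\in P^+}(A/J)^\n_{\gamma+\mu-\Theta\mu},
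\end{equation}
where the transition maps are right multiplications by the $d_\mu$ and are injective.
\end{thm}
\begin{proof}
By Lemma \ref{lem:generate}(2) and Proposition \ref{prop:grading}, the ideal $\cI^\dagger$ and the largest graded ideal $\bigcap_gg\cI$ contained in $\cI$ determine each other, compatibly with inclusions. This gives \eqref{eq:limit}, with injective transition maps by \eqref{eq:shift}. A prime ideal $\cI'$ contains $\bigcap_gg\cI$ if and only if it contains some $g\cI$. This proves the statement about inclusions. As $\Gamma$ is finite, it also proves injectivity on orbits.

For a $U$-stable ideal $J$ let $J_\dagger$ be the sum of the spaces $\phi(J^\n_\gamma)K_\eta$. By Proposition \ref{prop:grading} this is a graded ideal of $B$, and $J_\dagger\subseteq\cI$ holds if and only if $J\subseteq\cI^\dagger$. Moreover $(J_2)_\dagger(J_1)_\dagger\subseteq(J_1J_2)_\dagger$. Hence $\cI^\dagger$ is $U$-prime whenever $\cI$ is prime. It contains no $d_\mu$, because $\phi(d_\mu)$ is invertible. So $X(\cI^\dagger)\subseteq X$ by Proposition \ref{prop:criterion}.

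Conversely, let $J$ be $U$-prime with $X(J)\subseteq X$. We claim that $(J_\dagger)^\dagger=J$. Let $a\in A^\n_\gamma$ with $\phi(a)\in J_\dagger$. By homogeneity and \eqref{eq:shift} there is a weight $\mu$ with $\phi(ad_\mu)\in\phi(J^\n_{\gamma+\mu-\Theta\mu})$. Lemma \ref{lem:generate}(2) gives $ad_\mu\in J$. Proposition \ref{prop:criterion} and Lemma \ref{lem:regular} then give $a\in J$, which proves the claim.

By Zorn's lemma there is now an ideal $\cI$ which is maximal with $\cI^\dagger=J$. If two strictly larger ideals satisfied $\cI_1\cI_2\subseteq\cI$, then $\cI_2^\dagger\cI_1^\dagger\subseteq J$, contrary to the $U$-primeness of $J$. Hence $\cI$ is prime.
\end{proof}

\section{Ideals of $A$ via the cyclotomic KZ equation}\label{sec:KZ}
In this section we determine the $U$-prime ideals of $A$ which contain a maximal ideal of $Z$. We construct $\sigma$-braided module categories from classical enveloping algebras and identify them with the central quotients of $\cF(A)$.

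\subsection{The module categories}
Let $\Omega\in\g\ot\g$ be the Casimir tensor. As $\hbar\notin\Q$, the braided category $\cV$ is equivalent to the category of finite dimensional $G$-modules with Drinfeld's KZ associator and the braiding $\mathrm{flip}\circ q^{-\Omega}$, by an equivalence which preserves highest weights \cite{KL94}, \cite{NT11a}. A braided autoequivalence of $\cV$ which fixes all simple objects is monoidally isomorphic to the identity \cite{NT11b}. So the equivalence can be made compatible with the twist by $\sigma$. We fix such an equivalence and identify the two categories.

Let $s\in G\sigma$ have finite order $n$. After conjugation we may assume that $s=s_0\sigma$ with $s_0\in T^\sigma$. The centralizer $L=G^s$ is connected and reductive \cite{Ste68}. It has maximal torus $T^\sigma$, whose character group is $P/(1-\sigma)P$. Let $\lf=\g^s$, let $\Lambda$ be an admissible infinitesimal character of $\lf$, and let $N$ be the corresponding central quotient of $U(\lf)$.

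For a $G$-module $Y$ we regard $N\ot Y$ as a $U(\lf)$-bimodule, with diagonal left action and with right action on $N$. Let $\cN$ be the category of these bimodules. Its morphism spaces are $\Hom(N\ot Y,N\ot Y')=\Hom_L(Y,N\ot Y')$, where $L$ acts on $N$ by conjugation. Kostant's theorem \cite{Kos63} gives
\begin{equation}\label{eq:Kostant}
  \dim\Hom(N\ot Y,N)=\dim Y^{T^\sigma}=\sum_{\gamma\in(1-\sigma)P}\dim Y_\gamma .
\end{equation}

Let $C$ be the Casimir element of $\lf$, and for $M\in\cN$ put $D_{M,V}=\frac12(C_{M\ot V}-C_M)$. By \cite{Kos75} the eigenvalues of $D_{M,V}$ have the form $(\Lambda+\gamma',\gamma)+\frac12(\gamma,\gamma)$ with weights $\gamma,\gamma'$ of $T^\sigma$. So they lie in $\LL$. The cyclotomic KZ equation is
\begin{equation}\label{eq:KZ}
 H'(w)=\hbar\Big(\frac{nD_{M,V}}{w}+\sum_{k=0}^{n-1}\frac{\big((\Ad s^k\ot1)\Omega\big)_{V,V'}}{w-\epsilon^k}\Big)H(w),\qquad\epsilon=e^{2\pi i/n}.
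\end{equation}
It takes values in the finite dimensional algebra of endomorphisms of $M\ot V\ot V'$. The residue at infinity is $-\hbar nD_{M\ot V',V}$. Thus the eigenvalues of all residues lie in $\hbar\LL$, and
\begin{equation}\label{eq:nonres}
  \hbar\LL\cap\Q=0 .
\end{equation}
In particular the equation is nonresonant. It has unique solutions
\[
 H_0(w)=Q_0(w)\,w^{\hbar nD_{M,V}},\qquad H_1(w)=Q_1(w)\,(1-w)^{\hbar\Omega_{V,V'}}
\]
on the interval $(0,1)$ for which $Q_k$ is holomorphic at $w=k$ with $Q_k(k)=1$. Set $\Psi=H_1^{-1}H_0$. Let $s_V:V\to V^\sigma$ be given by the action of $s_0$. If $V$ is a module over $G\rtimes\langle\sigma\rangle$, we identify $V^\sigma$ with $V$, and then $s_V$ is the action of $s$.

\begin{prop}[{\cite{EE05}, \cite{Enr07}}]\label{prop:Enr}
The associator $\Psi:(M\ot V)\ot V'\to M\ot(V\ot V')$ makes $\cN$ a module category over $\cV$. It has the $\sigma$-braiding $e_{M,V}=\mathsf v\,s_V\,q^{-2D_{M,V}}$.
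\end{prop}
\begin{proof}
The module category axiom and \eqref{eq:E1} are the mixed pentagon and the octagon relation for the cyclotomic associator. The operator $s_Vq^{-2D_{M,V}}$ is the monodromy of the clockwise rotation $H(w)\mapsto s_VH(\epsilon^{-1}w)$, in accordance with our clockwise braiding. Both relations are proved in the cited papers as power series in $\hbar$. For fixed modules they are identities between meromorphic functions of $\hbar$, which are regular at our value by \eqref{eq:nonres}. Finally, $D_{M,V\ot V'}=D_{M\ot V,V'}+D_{M,V}$, and both this operator and $s_V\ot s_{V'}$ commute with $\Psi$. Together with \eqref{eq:E1} and the coproduct formula for $\mathsf v$ this gives \eqref{eq:E2}.
\end{proof}

\subsection{Central quotients of $A$}
By Section \ref{sec:twisted} we have a module functor $\Phi_N:\cF(A)\to\cN$. The bimodule $N$ has only scalar endomorphisms. Hence $Z$ acts on it by a character $\chi_{s,\Lambda}$, whose kernel we denote by $\mf_{s,\Lambda}$.

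\begin{prop}\label{prop:equiv}
The functor $\Phi_N$ induces an equivalence $\cF(A/\mf_{s,\Lambda}A)\to\cN$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:free}, formula \eqref{eq:Kostant} and the rigidity of $\cV$, corresponding morphism spaces have the same dimension. Let $E(Y)=\Hom(N,N\ot Y)$, and let $E'(Y)\subseteq E(Y)$ be the image of $\Phi_N$. By rigidity it suffices to show that $E'=E$.

Let $V$ be a $G\rtimes\langle\sigma\rangle$-module and let $V'$ be a $G$-module. We let \eqref{eq:KZ} for $M=N$ act on $E(V\ot V')$ by composition, and we write $D=D_{N,V}$. The subspace $E_1=E'(V\ot V')$ is stable under $\Omega_{V,V'}$, which is a morphism in $\cV$. The subspace $E_0=\Psi^{-1}E_1$ is stable under $s_Vq^{-2D}$, because $e_{N,V}=\Phi_N(\mathbf e_V)$. It is therefore stable under the $n$-th power $q^{-2nD}$. By \eqref{eq:nonres} the operator $D$ is a polynomial in $q^{-2nD}$. So $E_0$ is stable under $D$ and under $s_V$.

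Consider the horizontal family of subspaces
\[
  E_w=H_0(w)E_0=Q_0(w)E_0=Q_1(w)E_1 .
\]
The substitution $w\mapsto\epsilon w$ conjugates \eqref{eq:KZ} by $s_V$. Hence $Q_0(\epsilon w)=s_VQ_0(w)s_V^{-1}$ and $E_{\epsilon w}=s_VE_w$ for $|w|<1$. It follows that the family is invariant under the monodromy around $0$ and around each $\epsilon^k$, and hence also around infinity. By nonresonance it extends to a subbundle of the trivial bundle on $\mathbb P^1$, and this subbundle is preserved by the logarithmic connection. Its degree is an integer, and up to sign it is the sum of the traces of its residues. By \eqref{eq:nonres} the degree is zero. A subbundle of degree zero in a trivial bundle on $\mathbb P^1$ is constant. Hence $E_1=E_0$, and $E'(V\ot V')$ is stable under $s_V$ and $D$.

Let $\Ind N$ be the algebra of sections of $G\times^LN\to G/L$. Then $E(Y)=(\Ind N\ot Y)^G$. The subfunctor $E'$ corresponds to a $G$-submodule $R\subseteq\Ind N$ which contains $1$, and we have shown that $R\ot V$ is stable under $s_V$ and $D$. The operator $s_V$ is multiplication by the function $gL\mapsto gsg^{-1}\in\mathrm{End}(V)$. The conjugacy class of $s$ is closed, so the entries of these functions span $\C[G/L]$ as $V$ varies. Hence $R=\Ind N'$ for an $L$-submodule $N'\subseteq N$. Now $D$ is the sum of $\frac12C_V$ and the action of the Casimir tensor of $\lf$ on $N\ot V$. Taking $V$ faithful, we see that $N'$ is a left ideal. As $1\in N'$, we conclude that $N'=N$.
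\end{proof}

\begin{prop}\label{prop:center}
Every maximal ideal of $Z$ equals $\mf_{s,\Lambda}$ for a pair $(s,\Lambda)$, and this pair is unique up to $G$-conjugacy.
\end{prop}
\begin{proof}
Conjugate pairs give equivalent $\sigma$-braided categories and hence the same ideal. We use the following facts from \cite{Ste68} and \cite{Spr06}. The maximal ideals of $Z'=\C[G\sigma]^G$ correspond to the semisimple classes in $G\sigma$. Each such class meets $T^\sigma\sigma$. Restriction to $T^\sigma\sigma$ identifies $Z'$ with the invariants of the Weyl group $W^\sigma$ in the group algebra of $P^\sigma$.

By the choice of $\LL$, a semisimple element of $G\sigma$ is uniquely a commuting product $sq^{-2\Lambda}$ with $s$ of finite order and $\Lambda$ admissible. Here $\Lambda$ is viewed as a semisimple element of $\g^s$, and $q^{-2\Lambda}=\exp(-2\pi i\hbar\Lambda)$. It therefore suffices to find an isomorphism $\psi:Z'\to Z$ with
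\begin{equation}\label{eq:psi}
  \chi_{s,\Lambda}(\psi(f))=f(sq^{-2\Lambda})\qquad\text{for all $f\in Z'$ and all $(s,\Lambda)$.}
\end{equation}

Let $V=V(\nu)$ with $\sigma\nu=\nu$, extended to $G\rtimes\langle\sigma\rangle$. Composition with $\mathbf e_V\ot\id$ is an endomorphism of the free $Z$-module $\Hom_U(V\ot V^*,A)$, and it raises degrees by at most $(\nu,2\rho)$. By Proposition \ref{prop:free} its trace $y_\nu\in Z$ has degree at most $(\nu,2\rho)$. By Proposition \ref{prop:equiv} the number $\chi_{s,\Lambda}(y_\nu)$ is the trace of composition with $e_{N,V}\ot\id$ on $\Hom(N\ot V\ot V^*,N)$. We claim that this trace is $f_\nu(sq^{-2\Lambda})$, where
\[
  f_\nu(t\sigma)=q^{(\nu,\nu+2\rho)}\sum_\gamma q^{-(\gamma,\gamma)}\dim (V_\gamma)\,\tr(t\sigma|V_\gamma)\qquad\text{for }t\in T^\sigma
\]
and $\gamma$ runs over the weights of $T^\sigma$.

The operators $s_V$ and $D_{N,V}$ come from commuting endomorphisms of $\Hom_L(V\ot V^*,U(\lf))$, which is a free module over the center of $U(\lf)$. So the trace depends holomorphically on $\Lambda$, and we may compute it for generic $\Lambda$. Then $N$ can be replaced by the Verma module $M(\Lambda)$ of highest weight $\Lambda-\rho_\lf$. We have $M(\Lambda)\ot V=\bigoplus_\gamma M(\Lambda+\gamma)\ot V_\gamma$, and $2D$ acts on the summand for $\gamma$ by $2(\Lambda,\gamma)+(\gamma,\gamma)$. Moreover $\dim\Hom_\lf(M(\Lambda+\gamma)\ot V^*,M(\Lambda))=\dim V_\gamma$. This proves the claim.

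The function $f_\nu$ is $W^\sigma$-invariant and has highest weight $\nu$. So the $f_\nu$ form a basis of $Z'$, and $\psi(f_\nu)=y_\nu$ defines a linear map which satisfies \eqref{eq:psi}. By \eqref{eq:psi} this map is injective. It sends the span of the $f_\nu$ with $(\nu,2\rho)\le k$ into the span of the $z_\nu$ with $(\nu,2\rho)\le k$, which has the same finite dimension. Hence $\psi$ is bijective, and \eqref{eq:psi} shows that $\psi^{-1}$ is multiplicative.
\end{proof}

\begin{thm}\label{thm:A}
There is a bijection $(s,\p)\mapsto J(s,\p)$ from the set of labels onto the set of $U$-prime ideals of $A$ which contain a maximal ideal of $Z$. Inclusions between these ideals correspond to inclusions $\p\subseteq\p'$ for a common element $s$. Moreover,
\begin{equation}\label{eq:mult}
  [A/J(s,\p):V(\lambda)]=\dim\Hom_{G^s}\big(V(\lambda),U(\g^s)/\p\big)\qquad\text{for all }\lambda\in P^+ .
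\end{equation}
\end{thm}
\begin{proof}
By an ideal of a module category we mean a family of subspaces of the morphism spaces which is closed under composition with arbitrary morphisms and under the functors $-\ot V$. By rigidity the ideals of $\cF(A)$ are the families $\Hom_U(Y,J\ot Y')$ for $U$-stable ideals $J$, and composition of such families corresponds to the product of ideals. So by Proposition \ref{prop:equiv} the $U$-stable ideals of $A/\mf_{s,\Lambda}A$ correspond to the ideals of $\cN$.

The notion of an ideal of $\cN$ does not involve the associator. With the trivial associator, $\cN$ is the category of free modules over the $G$-algebra $\Ind N$. Its ideals therefore correspond to the $G$-stable ideals of $\Ind N$. As $L$ is connected, these correspond to the two-sided ideals of $N$. All these bijections preserve inclusions, products and the dimensions of the morphism spaces in the quotient categories. The prime ideals of $N$ are the primitive ideals of $U(\lf)$ with infinitesimal character $\Lambda$, see \cite[8.5]{Dix96}. The theorem now follows from Proposition \ref{prop:center}.
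\end{proof}

\section{The classification}\label{sec:class}
It remains to express the conditions in Theorem \ref{thm:spec} in terms of the conjugacy class $\cO=\cO(s,\p)$. We then prove Theorems I and II and give examples.

\subsection{Multiplicities and conjugacy classes}\label{sec:mult}
Fix a label $(s,\p)$, and let $L=G^s$ and $J=J(s,\p)$. By \eqref{eq:mult} the module $A/J$ has the same multiplicities as the finitely generated commutative $G$-algebra $\Ind\gr(U(\lf)/\p)$. Let $\mathfrak r$ be the nilradical of this algebra and let $S$ be the quotient by $\mathfrak r$. Then $S$ is the coordinate ring of the irreducible affine variety $G\times^L\overline{Lx}$. This variety has the dense orbit $G/Z_L(x)\cong\cO$. The sum $F=\bigoplus_{k\ge0}\mathfrak r^k/\mathfrak r^{k+1}$ is a finitely generated equivariant $S$-module of generic rank $m(\p)$, and it has the same multiplicities as $A/J$.

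The highest weight vectors of $S$ form a finitely generated domain, and those of $F$ form a finitely generated module over it \cite{Gro97}. The highest weights of $S$ form a monoid $P^+(S)$ which generates $P(\cO)$, since a semi-invariant rational function on an affine variety is a quotient of regular ones. This has three consequences.
\begin{enumerate}
\item[(a)] The set of highest weights of $A/J$ contains $P^+(S)$ and is covered by finitely many translates of $P^+(S)$.
\item[(b)] One has $X(J)=X(\cO)$.
\item[(c)] If the multiplicities of $A/J$ are bounded, then $\cO$ is spherical.
\end{enumerate}
For (c), note that two independent highest weight vectors of the same weight in the domain $S$ produce unbounded multiplicities, and that $S$ is multiplicity free exactly when $\cO$ is spherical.

\subsection{Primitive ideals and finite dimensional modules}
\begin{thm}\label{thm:prim}
The relation $\cI^\dagger=J(s,\p)$ defines a bijection between the $\Gamma$-orbits of primitive ideals $\cI\subset B$ and the labels $(s,\p)$ with $X(\cO)\subseteq X$. A primitive ideal $\cI'$ contains a $\Gamma$-conjugate of $\cI$ if and only if its label has the form $(s,\p')$ with $\p\subseteq\p'$.
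\end{thm}
\begin{proof}
By Theorems \ref{thm:spec} and \ref{thm:A} and by (b), the statement holds for the set of prime ideals of $B$ which contain $\phi(\mf)$ for some maximal ideal $\mf\subset Z$. We show that these are exactly the primitive ideals.

By \eqref{eq:equiv} the subalgebra $\phi(Z)$ is central. As $B$ has countable dimension over $\C$, it acts by scalars on each simple module. So every primitive ideal belongs to the set above. Conversely, $B$ is Noetherian: filtering by the degree in the $B_i$ gives as associated graded algebra the subalgebra of $U$ generated by $U^-$, $\cM_X$ and the $K_\eta$, see \cite[Sections 6, 7]{Kol14}. A Noetherian $\C$-algebra of countable dimension is a Jacobson ring \cite[9.1]{MR01}. There are only finitely many labels with a given pair $(s,\Lambda)$, so only finitely many prime ideals contain $\phi(\mf)$. Each of them is thus a finite intersection of primitive ideals, and hence is primitive.
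\end{proof}

\begin{thm}\label{thm:fd}
A label $(s,\p)$ belongs to the annihilator of a finite dimensional simple $B$-module $M$ if and only if $\cO$ is spherical and $P(\cO)$ is a subgroup of finite index in $P^{-\Theta}$. In this case the label determines $M$ up to isomorphism and twisting by $\Gamma$, and formula \eqref{eq:dim} holds.
\end{thm}
\begin{proof}
For a primitive ideal $\cI$ put $\bar B=B/\bigcap_gg\cI$ and $J=\cI^\dagger$. The ideal $\cI$ is the annihilator of a finite dimensional simple module $M$ if and only if $\bar B$ is finite dimensional. In this case $\cI$ determines $M$, and $\dim\bar B=|\Gamma\cdot M|(\dim M)^2$.

Assume that $\bar B$ is finite dimensional. By \eqref{eq:limit} the space $(A/J)^\n_\lambda$ embeds into $\bar B_{(\lambda,0)}$. Hence the multiplicities of $A/J$ are bounded, and $\cO$ is spherical by (c). The class of $(\lambda,0)$ in $\Xi$ determines $\lambda+\Theta\lambda$. So $\lambda+\Theta\lambda$ takes only finitely many values on the highest weights of $A/J$, and (a) gives $P(\cO)\subseteq P^{-\Theta}$. For each $\mu\in P^+$ we have $d_\mu\notin J$, so $A/J$ has a highest weight $\lambda=\mu-\Theta\mu+\beta$ with $\beta\in Q_X$. Here $2\beta=\lambda+\Theta\lambda$ is bounded. By (a) the lattice $P(\cO)$ therefore has finite index in $P^{-\Theta}$.

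Conversely, assume that $\cO$ satisfies both conditions. Then $X(\cO)=X$, so by Theorem \ref{thm:prim} the label belongs to a primitive ideal $\cI$. We compute $\dim\bar B$. Choose a highest weight vector $h\in S$ whose weight $\lambda$ lies in the relative interior of the cone spanned by $P^+(S)$. Then $\lambda_i>0$ precisely for $i\notin X$. Let $N_X$ be the unipotent radical of the parabolic subgroup which stabilizes $\C h$. As $S$ is multiplicity free with highest weights orthogonal to $Q_X$, the algebra $S^{N_X}[h^{-1}]$ is the group algebra of $P(\cO)$. By the local structure theorem \cite{BLV86} the locus $h\neq0$ is the product of $N_X$ and the spectrum of this algebra. Hence $F^{N_X}[h^{-1}]$ is a $P$-graded free module of rank $m(\p)$ over the group algebra of $P(\cO)$. The function
\[
  \delta(\gamma)=\dim F^{N_X}[h^{-1}]_\gamma
\]
is therefore periodic under $P(\cO)$, and its sum over $P/P(\cO)$ is $m(\p)$.

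The weights of the $h$-torsion submodule of $F^{N_X}$ lie within bounded distance of the boundary of the cone. So $\delta(\gamma)=\dim F^{N_X}_{\gamma+k\lambda}=\dim(A/J)^\n_{\gamma+k\lambda}$ for large $k$. Let $2\rho_X$ be the sum of the positive roots in $Q_X$. For large $k$ the weight $\mu=k\lambda+2\rho_X$ is regular dominant, so its multiples are cofinal in $P^+$, and $\mu-\Theta\mu=2k\lambda$. Now \eqref{eq:limit} gives $\dim\bar B_{(\gamma,\eta)}=\delta(\gamma)$. In particular $\delta$ is also periodic under $(1-\Theta)P$. The projection $\Xi\to P/(1-\Theta)P$ has kernel $P^\Theta/2P^\Theta$. Hence
\[
  \dim\bar B=2^{\rk P^\Theta}\sum_{\gamma\in P/(1-\Theta)P}\delta(\gamma)=2^{\rk P^\Theta}\,[P(\cO):(1-\Theta)P]\;m(\p).
\]
This is finite, and it proves \eqref{eq:dim}.
\end{proof}

\subsection{Examples}\label{sec:examples}
If $\p$ annihilates a finite dimensional simple $\g^s$-module $E$, then $\cO=G/G^s$ and $m(\p)=(\dim E)^2$. When $\Ad s$ is conjugate to $\theta$, the Cartan--Helgason theorem shows that $\cO$ satisfies the conditions of Theorem \ref{thm:fd}. So every finite dimensional simple $\g^\theta$-module with admissible infinitesimal character labels a $\Gamma$-orbit of simple $B$-modules.

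For a split pair one has $\Theta=-1$. The conditions then say that $\cO$ is spherical and has the dimension of a Borel subgroup, and \eqref{eq:dim} reads
\[
  |\Gamma\cdot M|(\dim M)^2=[P(\cO):2P]\,m(\p).
\]
For $G=SL_{2k+1}$ the coset $G\sigma$ is the variety of bilinear forms of determinant one. Besides the symmetric forms it contains the spherical class $SL_{2k+1}/Sp_{2k}$ of forms whose symmetric part has rank one. This class yields a second series, indexed by the simple $\mathfrak{sp}_{2k}$-modules, in agreement with the nonclassical series of \cite{IK05}. For three exceptional split pairs the classification in \cite{CCC05} gives the following complete list of classes.
\begin{center}
\begin{tabular}{ccll}
$\g$ & $\dim\cO$ & type of $\g^s$ & nilpotent orbit in $\g^s$\\ \hline
$G_2$ & $8$ & $A_1\times A_1$ & zero\\
 & & $G_2$ & $\tilde A_1$\\ \hline
$F_4$ & $28$ & $C_3\times A_1$ & zero\\
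 & & $B_4$ & minimal\\
 & & $F_4$ & $A_1+\tilde A_1$\\ \hline
$E_8$ & $128$ & $D_8$ & zero\\
 & & $E_8$ & $4A_1$\\ \hline
\end{tabular}
\end{center}
Each row contributes one $\Gamma$-orbit of simple modules for each primitive ideal of $U(\g^s)$ which has admissible infinitesimal character and whose associated variety is the closure of the given orbit. There are no other finite dimensional simple modules.

In type $G_2$ the ideals in the second row are the maximal ideals whose infinitesimal character is regular with integral root system $A_1\times A_1$, see \cite{BV83}. So up to signs the finite dimensional simple $B$-modules in this case form two series. The first is indexed by the simple finite dimensional $\mathfrak{sl}_2\times\mathfrak{sl}_2$-modules, and the second by these infinitesimal characters.

\end{document}
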